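\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\SL}{SL}

\title{On Exact Symplectic Cobordisms and Giroux Torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article concerns exact symplectic cobordisms whose concave end is a torus bundle with one of its standard twisted contact structures. Using a locally convex contact form on that end, we determine how certain holomorphic spheres can break, and deduce that the convex end, which is arbitrary, has no more Giroux torsion than the concave end. In particular, there is an exact cobordism from the tight torus $(T^3,\xi_k)$ to $(T^3,\xi_l)$ if and only if $k\ge l$. We also bound the torsion, up to an additive constant, for concave ends glued from surface bundles. This gives infinite strictly descending chains in the exact cobordism order, even on homology spheres.
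\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Closed contact $3$--manifolds are preordered by exact symplectic cobordism. We write $Y\prec Y_+$ if there is a connected exact cobordism with concave end $Y$ and convex end $Y_+$. This holds, for instance, when $Y_+$ is obtained from $Y$ by Legendrian surgery. This article is about the behavior of Giroux torsion under this relation.

We recall the definition. Let $T^2=\R^2/\Z^2$ have coordinates $q=(q_1,q_2)$, and put $e(\theta)=(\cos\theta,\sin\theta)$. A \emph{layer of angle $m\pi$} in $Y$ is a contact embedding of
\[
\bigl([0,m\pi]\times T^2,\ \ker\la e(\theta),dq\ra\bigr).
\]
The \emph{Giroux torsion} $\Tor(Y)$ is the supremum of the integers $n$ for which $Y$ contains a layer of angle $2n\pi$, or zero if there is no such layer. The basic examples are the structures $\xi_k=\ker\la e(\theta),dq\ra$ on $T^3=\R/2\pi k\Z\times T^2$, for $k\ge1$. They exhaust the tight contact structures on $T^3$ up to contactomorphism, and $\Tor(T^3,\xi_k)=k-1$ \cite{giroux,kanda}.

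Torsion can always be lowered by Legendrian surgery, by a theorem of Lisca and Stipsicz \cite{ls}. The problem is whether an exact cobordism can raise it. It cannot create torsion from a strongly fillable manifold, by work of Eliashberg \cite{eliashberg-torus} and Gay \cite{gay}. On the other hand, a connected manifold with positive torsion has a \emph{non-exact} strong cobordism to every closed contact $3$--manifold \cite{gay,wendl-nonexact}. Any obstruction to raising a torsion that is already positive must therefore use exactness.

The known obstructions of this kind do not measure the amount of torsion. Hofer's argument \cite{hofer} shows that a hypertight manifold (one admitting a Reeb field without contractible closed orbits) does not precede an overtwisted one. Latschev and Wendl \cite{lw} refined this to the order of algebraic torsion, and obtained infinite strictly ascending chains. But that order equals one for every hypertight manifold with positive Giroux torsion. The finer hierarchy of Moreno and Zhou \cite{mz} (see \cite{zhou} for recent computations) also takes values in a well-ordered set, so it is eventually constant along a descending chain such as
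\[
\cdots\prec(T^3,\xi_3)\prec(T^3,\xi_2)\prec(T^3,\xi_1).
\]
The twisted Ozsv\'ath--Szab\'o invariant does record the number of turns around a torus \cite{gh}, but it loses this information once the homology class of the torus is killed, which a cobordism with $3$--handles might do. To our knowledge, the existence of an exact cobordism from $(T^3,\xi_k)$ to $(T^3,\xi_l)$ has been open for every pair $2\le k<l$. We settle this problem, for the following class of concave ends and for all convex ends.

\begin{definition}\label{def:bundle}
Let $B\in\SL_2(\Z)$, and let $g:\R\to\R$ be a lift of its action on rays, so that $Be(\theta)$ is a positive multiple of $e(g(\theta))$. Suppose that $g(\theta)>\theta$ for all $\theta$. The \emph{twisted torus bundle} $Y_g$ is the quotient of $(\R\times T^2,\ker\la e(\theta),dq\ra)$ by the map $(\theta,q)\mapsto(g(\theta),B^{-T}q)$.
\end{definition}

These structures belong to the family studied by Giroux \cite{giroux}. Every orientable torus bundle over the circle carries infinitely many of them, and $g(\theta)=\theta+2\pi k$ gives $(T^3,\xi_k)$.

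\begin{theorem}\label{thm:main}
Let $Y$ be a twisted torus bundle, and let $Y_+$ be a closed contact $3$--manifold with $Y\prec Y_+$. Then
\[
\Tor(Y_+)\le\Tor(Y).
\]
More precisely, suppose that $Y_+$ contains $\ell\ge1$ disjoint layers of angles $m_1\pi,\dots,m_\ell\pi$, with integers $m_i\ge2$, and put $N=\sum_i(m_i-1)$. Then $Y$ contains a layer of angle $(N+1)\pi$ that is a union of fibers.
\end{theorem}

\begin{corollary}\label{cor:torus}
We have $(T^3,\xi_k)\prec(T^3,\xi_l)$ if and only if $k\ge l$. More generally, for integers $k,l\ge0$ we have $Y_{g+2\pi k}\prec Y_{g+2\pi l}$ if and only if $k\ge l$.
\end{corollary}

The first half of the proof applies to many more manifolds, though there it gives a bound that we do not claim to be sharp.

\begin{theorem}\label{thm:fibered}
Let $M$ be a closed connected oriented $3$--manifold obtained by gluing surface bundles over the circle along their boundary tori, where the fibers have nonempty boundary and negative Euler characteristic. There are hypertight contact structures $\zeta_0,\zeta_1,\dots$ on $M$ and an integer $C$ such that $\Tor(M,\zeta_n)\ge n$, $(M,\zeta_{n+1})\prec(M,\zeta_n)$, and
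\[
(M,\zeta_n)\prec Y_+\quad\Longrightarrow\quad\Tor(Y_+)\le n+C .
\]
In particular, a subsequence of the $\zeta_n$ is an infinite strictly descending chain.
\end{theorem}

For example, $M$ can be the splice of two nontrivial fibered knots. This is an integral homology sphere, and for $n\ge1$ the Ozsv\'ath--Szab\'o invariant of $\zeta_n$ vanishes even with twisted coefficients \cite{gh}.

Here is an outline of the argument. The symplectization of a twisted torus bundle is a Lagrangian torus fibration over an affine cone. In section \ref{sec:convex} we choose a contact form whose Liouville class is locally convex. A holomorphic cylinder with two positive ends then behaves like a straight line in the cone, and subtends an angle of exactly $\pi$ at the vertex. In section \ref{sec:construction} we cut the convex end of the cobordism so as to produce $N$ disjoint holomorphic spheres of square zero. In section \ref{sec:spheres} we deform these spheres until they break at the concave end. Each family then occupies an angle $\pi$ of the cone, and different families occupy disjoint angles. A version of this count proves Theorem \ref{thm:fibered}.

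Theorem \ref{thm:main} requires one more half turn, which we find in section \ref{sec:walls}. The broken spheres sweep out Levi-flat walls, and the walls divide the cone into sectors. If no unoccupied sector had angle greater than $\pi$, we could cut out of the cobordism a symplectic filling of a kind known not to exist. Section \ref{sec:background} collects the results that we quote. No gluing theorem or virtual perturbation is needed.

\subsection{Sources of the method}

The key idea comes from Pascaleff's computation of the symplectic cohomology of log Calabi--Yau surfaces \cite[\S\S6.1, 8.3]{pascaleff}, which adapts an argument of Bourgeois and Colin \cite{bc}. It consists of making the Liouville class locally convex, slicing a holomorphic curve by the torus fibers, and using the positivity of the energy between slices. The cut in section \ref{sec:construction} is a version of Gay's construction \cite{gay}. Filling a region by deforming one curve follows McDuff \cite{mcduff} and Wendl \cite{wendl-fillable}. Circles of holomorphic planes, and the straightening of their ends, were used for Lagrangian tori by Dimitroglou Rizell, Goodman and Ivrii \cite{dgi}.

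\section{Cobordisms and holomorphic curves}\label{sec:background}

\subsection{Conventions}

Contact structures are cooriented, a contact form $\alpha$ orients the manifold by $\alpha\wedge d\alpha$, and $R$ is its Reeb field. An \emph{exact cobordism} from $Y$ to $Y_+$ is a compact symplectic manifold $(W,\omega=d\lambda)$ with boundary $Y\sqcup Y_+$, such that $\lambda$ restricts to contact forms for the given structures and the Liouville field points inward along $Y$ and outward along $Y_+$. A boundary component of a symplectic $4$--manifold is \emph{weakly convex} if it carries a contact structure, positive for the boundary orientation, on which $\omega$ is positive.

\subsection{Holomorphic curves}

Let $(X,\omega)$ be a symplectic $4$--manifold that is compact apart from a negative end $((-\infty,0]\times Y,d(e^s\alpha))$, where $\alpha$ is Morse--Bott. Let $J$ be a compatible almost complex structure that is cylindrical on the end. A \emph{curve} is a connected holomorphic curve of finite energy in $\Int X$ or in $\R\times Y$, asymptotic to a closed Reeb orbit at each puncture. A \emph{plane} is a sphere with one puncture, and a \emph{cylinder} is a sphere with two.

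If $f$ is the projection to $Y$ of a curve in $\R\times Y$, then $f^*d\alpha\ge0$, with equality exactly where the image of $df$ is tangent to $R$. A nonconstant curve in $\R\times Y$ has a positive puncture, and its total action at the negative punctures is at most that at the positive ones. For a curve in $X$, Stokes' theorem bounds the Hofer energy and the total action at the punctures by the $\omega$--area.

\begin{theorem}[\cite{behwz}]\label{thm:compactness}
Let $u_n$ be a sequence of spheres, or of planes, in $X$ that have bounded area and avoid a neighborhood of $\partial X$. A subsequence converges to a stable holomorphic building, with a main level in $X$ and finitely many lower levels in $\R\times Y$. Its dual graph is a tree, and it has as many unmatched punctures as $u_n$. Chern numbers and intersection numbers with compact surfaces are preserved in the limit, and the area does not increase.

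Along this subsequence, the accumulation points in $X$ of points $x_n\in u_n$ are the points of the main level. When $s(x_n)\to-\infty$, the accumulation points of the projections of $x_n$ to $Y$ are the points on the projections of the lower levels and on the asymptotic orbits of the building.
\end{theorem}

\begin{theorem}[{\cite[\S2.6, Appendix E]{ms}, \cite{hls}}]\label{thm:four}
Intersections of distinct simple curves are isolated and positive, so they persist under small perturbations. A simple curve that is a $C^\infty_{\mathrm{loc}}$ limit of embedded curves is embedded. An embedded sphere of square zero has a neighborhood foliated by embedded holomorphic spheres.
\end{theorem}

\begin{theorem}[\cite{bourgeois,hwz2,hwz4,wendl-transversality}]\label{thm:planes}
Let $J$ be generic on a relatively compact open set $O$. The simple planes through $O$, with unconstrained asymptotic orbit, form a manifold whose dimension is the Fredholm index. The planes of a smooth family converge exponentially to trivial cylinders, together with their derivatives in the domain and in the parameter, locally uniformly in the parameter.

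At an embedded plane, the tangent vectors are the bounded solutions $\eta$ of a real linear Cauchy--Riemann equation on the normal bundle. A nonzero solution has only positive zeros. In coordinates $(\sigma,x)\in(-\infty,0]\times\R/\Z$ at the puncture it has the form $e^{\mu\sigma}(v(x)+o(1))$, where $v$ is an eigenfunction of the asymptotic operator with eigenvalue $\mu\ge0$. The winding number of an eigenfunction is nondecreasing in the eigenvalue, and each winding number occurs with total multiplicity two.
\end{theorem}

\subsection{Fillings and surgeries}

\begin{theorem}\label{thm:fillings}
Let $V$ be a compact connected symplectic $4$--manifold with nonempty weakly convex boundary.
\begin{enumerate}
\item $V$ contains no embedded symplectic sphere of square zero.
\item If a component of $\partial V$ is a union of two solid tori, then $\partial V$ is connected.
\end{enumerate}
\end{theorem}

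Part (1) follows from McDuff's theorem \cite{mcduff} after closing up $V$ by caps with $b_2^+>1$ \cite{eliashberg-cap}; compare \cite{gay}. Part (2) is Etnyre's theorem that a weak semifilling of a planar contact manifold has connected boundary \cite{etnyre}. It applies because all contact structures on $S^3$, $S^1\times S^2$ and lens spaces are planar \cite{etnyre,schonenberger}.

\begin{theorem}\label{thm:boundary}
\begin{enumerate}
\item A boundary component of a symplectic $4$--manifold that is fibered over the circle by symplectic spheres can be closed up by a compact symplectic cap \cite{eliashberg-cap}.
\item A smooth plane field $\ker\beta$ with $\beta\wedge d\beta\ge0$ on a closed oriented $3$--manifold, other than the foliation of $S^1\times S^2$ by spheres, is a $C^0$ limit of positive contact structures \cite{et}.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{ls}]\label{thm:surgery}
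A layer of angle $2n\pi$, $n\ge1$, can be shortened by $2\pi$ by a sequence of Legendrian surgeries.
\end{theorem}

\section{Locally convex contact forms}\label{sec:convex}

\subsection{Basics}

A \emph{convex chart} for a contact form $\alpha$ is an open set $I\times T^2$, with $I$ an interval, on which
\[
\alpha=\la a(t),dq\ra,\qquad \det(a,a')>0,\qquad\det(a',a'')>0 .
\]
In the language of \cite{pascaleff}, the Liouville class $a(t)$ is locally convex. The change of coordinates $(t,q_1,q_2)\mapsto(-t,q_1,-q_2)$ preserves these conditions, so the two directions of $t$ play the same role.

The Reeb field is $r(t)\cdot\partial_q$, where $\la a,r\ra=1$ and $\la a',r\ra=0$. It is tangent to the tori $T_t=\{t\}\times T^2$. Let $\phi(t)$ be a continuous argument of $r(t)$. Then $a'(t)$ has argument $\phi(t)+\pi/2$, so that $\phi'>0$ and
\begin{equation}\label{eq:sine}
\la a'(t),e(\vartheta)\ra=|a'(t)|\sin(\vartheta-\phi(t)).
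\end{equation}
In particular, $\la a'(t),\rho\ra$ has only simple zeros when $\rho\ne0$. We call $\phi(t_2)-\phi(t_1)$ the \emph{Reeb angle} of the interval $(t_1,t_2)$. The closed orbits in the chart fill the tori on which $r$ has rational slope, and these tori are Morse--Bott because $\phi'>0$.

\begin{definition}\label{def:admissible}
A Morse--Bott contact form $\alpha$ on a closed connected $3$--manifold $Y$ is \emph{admissible} if $Y=L\cup P$ in one of the following ways.
\begin{enumerate}
\item $P=\emptyset$, $L$ is a twisted torus bundle, and the cover $\R\times T^2$ is a convex chart.
\item $L$ and $P$ are compact submanifolds meeting along their common nonempty boundary. Each component of $L$ has the form $[t^-,t^+]\times T^2$ inside a convex chart. Each component of $P$ fibers over the circle with fiber of negative Euler characteristic. The pullback $\kappa$ of the length form of the circle satisfies $\kappa(R)>0$ on $\Int P$ and $\kappa(R)=0$ on $\partial P$.
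\end{enumerate}
We write $\pr:L\to S$ for the torus fibration, so $S$ is a circle or a union of closed intervals. A \emph{long arc} in $\Int S$ is the image of an open interval of Reeb angle $\pi$, or a nonempty open interval with an endpoint in $\partial S$.
\end{definition}

The tori $T_t$ and the components of $P$ are $\pi_1$--injective in $Y$. A closed orbit is either essential in some $T_t$ or lies in $P$ and has positive $\kappa$--period. Hence an admissible form has no contractible closed orbit.

\subsection{Examples}

\subsubsection{Torus bundles}\label{sec:bundles}

Choose a coordinate $t$ on the cover $\R\times T^2$ of $Y_g$ with $\theta(t+1)=g(\theta(t))$. A partition of unity on the base gives a contact form $\la a(t),dq\ra$, where $a(t)$ is a positive multiple of $e(\theta(t))$ and $a(t+1)=Ba(t)$.

\begin{lemma}
After multiplication by a positive periodic function of $t$, this form is admissible.
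\end{lemma}

\begin{proof}
Rescale so that $\det(a,a')=1$. Then $a''+Qa=0$ for a periodic function $Q$. Let $h>0$ be the principal periodic eigenfunction of this operator, with $h''+Qh=\mu h$. The path $b=a/h$ satisfies
\[
\det(b,b')=h^{-2},\qquad\det(b',b'')=h^{-3}(h''+Qh)=\mu h^{-2},
\]
so we must show that $\mu>0$. Since $\theta$ is unbounded, the first coordinate $y$ of $a$ is positive between two consecutive simple zeros $t_0<t_1$. Then
\[
\mu\int_{t_0}^{t_1}hy\,dt=\int_{t_0}^{t_1}(h''y-hy'')\,dt=h(t_0)y'(t_0)-h(t_1)y'(t_1)>0.\qedhere
\]
\end{proof}

Normalize $\phi$ so that $\phi+\pi/2$ lies in $(\theta,\theta+\pi)$. The map $g$ sends this interval onto $(g(\theta),g(\theta)+\pi)$, and $a'(t+1)=Ba'(t)$. Therefore
\begin{equation}\label{eq:monodromy}
\phi(t+1)+\pi/2=g\bigl(\phi(t)+\pi/2\bigr).
\end{equation}
Since $g(\theta+\pi)=g(\theta)+\pi$, the translation $t\mapsto t+1$ preserves the property that a Reeb angle is less than, equal to, or greater than $\pi$.

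\subsubsection{Unions of surface bundles}\label{sec:fibered}

Write the manifold $M$ of Theorem \ref{thm:fibered} as a union of surface bundles joined by products $I\times T^2$. The Thurston--Winkelnkemper construction gives a positive contact form on each surface bundle, with $\kappa(R)>0$. Near the boundary it equals $\la a(t),dq\ra$ with $a$ moving along a straight line, and $\kappa$ has constant coefficients.

On each product we look for a form $\la e(\theta),dq\ra/h(\theta)$ with $h>0$. The germs of $h$ at the two ends are prescribed and satisfy $h''+h=0$. The convexity condition is $h''+h>0$, and we may add any multiple of $2\pi$ to the length of the $\theta$--interval. An ellipse centered at the origin corresponds to a positive periodic function with $h''+h>0$. We bend each germ so that $h''+h$ becomes positive, and then join it to its osculating centered ellipse. A sufficiently slow linear interpolation from each ellipse to the function $h=1$ preserves the inequality. We arrange that $h=1$ on an interval of length greater than $2\pi$.

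Now enlarge each surface bundle into the adjacent products, as far as the first torus on which $\kappa(R)=0$. Call the result $P$, and let $L$ be the closure of its complement. Near each component of $\partial P$, choose a torus in $\Int P$ that lies in the convex chart and has irrational slope. A generic small perturbation of the form, supported in the part of $P$ beyond these tori, makes the orbits there nondegenerate and keeps $\kappa(R)>0$. Orbits of bounded period stay away from the irrational tori, so the resulting form $\alpha_0$ is Morse--Bott, and hence admissible.

Let $\alpha_n$ be obtained by lengthening one interval on which $h=1$ by $2\pi n$, and put $\zeta_n=\ker\alpha_n$. Then $\alpha_n$ is admissible and $\Tor(M,\zeta_n)\ge n$. Theorem \ref{thm:surgery} gives $(M,\zeta_{n+1})\prec(M,\zeta_n)$.

\section{Construction of the symplectic manifold}\label{sec:construction}

From now on $\alpha$ is an admissible form on $Y$, and $(W,d\lambda)$ is a connected exact cobordism from $Y$ to $Y_+$. We assume that $Y_+$ contains $\ell\ge1$ disjoint layers of angles $m_i\pi$, with $m_i\ge2$, and we put $N=\sum(m_i-1)$.

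\subsection{Step 1: normalizing the ends}

The characteristic foliation of a surface determines the germ of the contact structure along it. Hence each layer extends to $[-\epsilon,m_i\pi+\epsilon]\times T^2$. Choose a contact form $\alpha_+$ on $Y_+$ equal to $\la e(\theta),dq\ra$ on the extended layers, replacing $q$ by $-q$ if the coorientation requires it. Complete $W$. After multiplying $\lambda$ and $\alpha$ by positive constants, the completion has disjoint ends
\[
\bigl((-\infty,0]\times Y,\ e^s\alpha\bigr),\qquad\bigl([0,\infty)\times Y_+,\ e^s\alpha_+\bigr).
\]
Over the layers we put $p=e^se(\theta)$, so that $\lambda=p_1\,dq_1+p_2\,dq_2$.

\subsection{Step 2: cutting along a polygon}

Let $K$ be large, and discard the part $\{e^s>K\}$ of the positive end. Over each layer, of angle $m\pi$ say, discard also
\[
\{0<\theta<m\pi,\ |p_2|>2\}\ \cup\ \{\pi/2<\theta<m\pi-\pi/2,\ |p_1|>2\}.
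\]
The new boundary lies over a polygonal path. This path enters from $|p|=K$ along the line $p_2=2$, winds around the square $\max(|p_1|,|p_2|)=2$, and leaves along one of the lines $p_2=\pm2$. It has $m$ horizontal edges and $m-1$ vertical ones. Perform the symplectic cut, collapsing the $q_2$--circles over the horizontal edges and the $q_1$--circles over the vertical ones. Call the resulting connected symplectic manifold $(X,\omega)$.

The vertical edges give disjoint symplectic spheres $F_1,\dots,F_N$ of square zero and area $4$. We call the surfaces over the horizontal edges \emph{sections}. The first and last sections of each layer are disks with boundary on $\partial X$, and the others are spheres of square zero. Each $F_j$ meets exactly two sections $D_j^-$ and $D_j^+$, once each and orthogonally. Different indices $j$ give different pairs, so the classes $[F_j]$ are distinct. Let $\Delta$ be the union of the sections and the $F_j$. On $X\setminus\Delta$ we still have $\omega=d\lambda$.

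\subsection{Step 3: making the boundary convex}

The boundary $\partial X$ is nonempty, and we claim that it is weakly convex. Near the end $\theta=0$ of a layer put
\[
\lambda'=\lambda-2\chi(\theta)\,dq_2,
\]
where $\chi=0$ near $-\epsilon$ and $\chi=1$ for $\theta\ge-\epsilon/2$. Do the same at $\theta=m\pi$, with the appropriate sign, and put $\lambda'=\lambda$ near the rest of $\partial X$.

Where $\chi$ varies, the restrictions of $\lambda'\wedge d\lambda'$ and $\lambda'\wedge\omega$ to $\partial X$ both have the form $(K^2+O(K))\,\alpha_+\wedge d\alpha_+$. Where $\chi=1$, we have $\lambda'=p_1\,dq_1+(p_2-2)\,dq_2$. This is a primitive of $\omega$ that is smooth across the section, and its Liouville field points out of $|p|\le K$. So $\xi'=\ker\lambda'|_{\partial X}$ is a positive contact structure on which $\omega>0$. Along the boundary of a section, $\xi'$ is the symplectic normal plane of that section.

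\subsection{Step 4: choosing the almost complex structure}\label{sec:J}

Choose a compatible $J$ that is cylindrical on the negative end, preserves $\xi'$, and makes the components of $\Delta$ holomorphic. Then $\partial X$ is strictly $J$--convex. By the maximum principle it has a collar that no nonconstant curve enters. We take $J$ generic outside $\Delta$, the collar and the negative end.

When $Y$ is a torus bundle, we specify $J$ on the end by
\begin{equation}\label{eq:J}
J\partial_t=r'(t)\cdot\partial_q .
\end{equation}
This is well defined on $Y$. It is allowed because $\la a,r'\ra=0$ and $\la a',r'\ra>0$.

\begin{lemma}\label{lem:meets}
Let $u$ be a nonconstant curve in $X$. Its intersection number with each component of $\Delta$ is nonnegative. If $u\cdot F_j=0$ for all $j$, then $u$ has positive intersection number with some section.
\end{lemma}

\begin{proof}
If $u$ missed $\Delta$, Stokes' theorem would give it zero area, since $\lambda=e^s\alpha$ tends to zero at the negative punctures. So $u$ meets $\Delta$. If $u$ is not contained in $\Delta$, both claims follow from positivity of intersections. Otherwise $u$ covers a sphere in $\Delta$. These spheres have square zero, which proves the first claim. Every section meets some $F_j$, so under the hypothesis of the second claim $u$ covers some $F_j$, and then $u\cdot D_j^+>0$.
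\end{proof}

This lemma is where the exactness of $W$ is used.

\section{The families of spheres}\label{sec:spheres}

In this section we attach disjoint long arcs to the spheres $F_j$ and prove Theorem \ref{thm:fibered}.

\subsection{Holomorphic cylinders in $Y$}

The following statement adapts \cite[Theorem 6.1]{pascaleff} to cylinders that may have positive ends on different tori, and that may enter $P$.

\begin{theorem}\label{thm:cylinders}
Let $f$ be the projection to $Y$ of a cylinder in $\R\times Y$.
\begin{enumerate}
\item If one puncture is negative, then either $f$ misses $\Int L$ or its image is a closed Reeb orbit.
\item If both punctures are positive, there is a long arc $I$ such that $f$ meets every fiber over $I$.
\end{enumerate}
\end{theorem}

Call a level $t$ of a convex chart \emph{regular} if $f$ is transverse to $T_t$ and neither asymptotic orbit lies in $T_t$. The regular levels form an open dense set. For such $t$ the set $f^{-1}(T_t)$ is a finite union of circles, which we call \emph{slices}.

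\begin{lemma}\label{lem:slice}
Let $c$ be a slice at level $t$, oriented as the boundary of the side on which the level is smaller, and let $\rho\in H_1(T^2)=\Z^2$ be its class. Then $\la a'(t),\rho\ra>0$.
\end{lemma}

\begin{proof}
As the level varies near $t$, the slice sweeps out a tube. On the tube $df$ is nowhere tangent to $R$, so $f^*d\alpha>0$. By Stokes' theorem, $\la a(\cdot),\rho\ra$ is strictly increasing near $t$. Thus $\rho\ne0$, and the derivative is nonnegative near $t$. It cannot vanish at $t$, because its zeros are simple.
\end{proof}

Since the tori are $\pi_1$--injective, every slice is essential in the domain cylinder. The slices are therefore linearly ordered along it.

\begin{proof}[Proof of Theorem \ref{thm:cylinders}]
Suppose first that there is no slice in $\Int L$. By Sard's theorem, $f$ either lies in one fiber or lies in $P$. If it lies in a fiber then $f^*d\alpha=0$, so its image is an orbit, and for homological reasons one puncture is negative. Suppose that it lies in $P$ and has two positive ends $\gamma_1,\gamma_2$. Their $\kappa$--periods are nonnegative and sum to zero, so both lie in $\partial P$. The cylinder lifts to the infinite cyclic cover $\Sigma\times\R$ of its component of $P$, where $\Sigma$ is the fiber. Thus $\gamma_1$ and $\gamma_2^{-1}$ are freely homotopic in $\Sigma$. As $\Sigma$ has negative Euler characteristic, they are the same multiple of the same boundary circle. This is impossible, since $R$ orients all the circles in one component of $\partial\Sigma\times\R$ in the same way.

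It remains to show that if there is a slice $c$ at a level $t_0\in\Int S$, then both punctures are positive and $f$ covers a long arc. When $P=\emptyset$, the map $f$ lifts to $\R\times T^2$, because $c$ generates the fundamental group of the domain; we then put $t^\pm=\pm\infty$. Otherwise let $[t^-,t^+]$ be the component of $S$ containing $t_0$. Let $\rho$ be the class of $c$ as in Lemma \ref{lem:slice}, and let $A$ be the half-cylinder bounded by $c$ that starts into $t>t_0$.

We claim that $A$ cannot turn back. Let $t>t_0$ be a regular level of the chart, and consider the first slice on $A$ after $c$ that has level $t_0$ or $t$. If there is none, then $f(A)\subset[t_0,t)\times T^2$. Otherwise it bounds, together with $c$, an annulus mapped into $[t_0,t]\times T^2$. If its level were $t_0$, its class would be $-\rho$, and Lemma \ref{lem:slice} could not hold for both circles. So its level is $t$, its class is $\rho$, and
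\begin{equation}\label{eq:forward}
\la a'(t),\rho\ra>0 .
\end{equation}
There are now two cases.

\emph{Case 1: $f(A)\subset[t_0,t^+]\times T^2$.} The end of $A$ lies at a level $t_*>t_0$, and \eqref{eq:forward} holds for all regular $t\in(t_0,t_*)$. The class $\rho$ is a positive or negative multiple of $r(t_*)$, according to the sign of the puncture. For $t$ slightly less than $t_*$, equation \eqref{eq:sine} gives $\la a'(t),r(t_*)\ra>0$. Hence the puncture is positive.

\emph{Case 2: $A$ reaches a slice $c'$ at a level slightly above $t^+$.} Then \eqref{eq:forward} holds on both sides of $t^+$, so $\la a'(t^+),\rho\ra>0$. Let $k\in H^1(T^2;\R)$ be the class of $\kappa$. Averaging $\kappa(R)$ over the tori gives $\la k,r(t^+)\ra=0$, and $\la k,r(t)\ra>0$ for $t>t^+$. By \eqref{eq:sine}, $k$ is a positive multiple of $a'(t^+)$. Thus
\begin{equation}\label{eq:kappa}
\kappa(\rho)>0 .
\end{equation}

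Suppose that $A$ leaves $P$ after $c'$. Enlarge $P$ by thin collars bounded by regular tori, so thin that $A$ leaves the enlargement too, and let $c''$ be the first slice at which it does so. Orient $c''$ as a boundary of the annulus between $c'$ and $c''$. Then $\kappa(c'')=\kappa(\rho)>0$. But the half-cylinder bounded by $c''$ that contains $c'$ enters $\Int P$, so it also falls under Case 2. For it, \eqref{eq:kappa} reads $\kappa(-c'')>0$, a contradiction. So $A$ stays in $P$ after $c'$. Its asymptotic orbit has nonnegative $\kappa$--period, and \eqref{eq:kappa} shows that the puncture is positive.

The same reasoning applies to the other half of the cylinder, so both punctures are positive. If either half falls under Case 2, then $f$ covers an interval with an endpoint in $\partial S$. Otherwise the ends lie at levels $t_1<t_0<t_2$, and $\rho$ is a positive multiple of both $-r(t_1)$ and $r(t_2)$. Moreover $\la a'(t),\rho\ra\ge0$ on $(t_1,t_2)$. By \eqref{eq:sine}, this interval has Reeb angle $\pi$.
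\end{proof}

\subsection{Degenerations}

Let $\cM_j$ be the space of embedded $J$--holomorphic spheres in the class $[F_j]$, and let $U_j\subset X$ be their union. By Theorem \ref{thm:four}, $U_j$ is a nonempty open set. Any two spheres in $\bigcup_j\cM_j$ are disjoint or equal, so the sets $U_j$ are pairwise disjoint.

Let $E$ be the union of all simple $J$--holomorphic spheres of negative square. Each is unique in its homology class, so there are countably many. By general position, $Q\setminus E$ is connected and dense in $Q$ for every connected open set $Q\subset\Int X$.

\begin{proposition}\label{prop:limits}
The limit building of a sequence in $\cM_j$ is one of the following:
\begin{enumerate}
\item a sphere in $\cM_j$;
\item two spheres contained in $E$, joined at a node;
\item two simple planes in $X$, joined by a cylinder in $\R\times Y$ with two positive punctures. One plane has intersection number one with $D_j^-$, the other has intersection number one with $D_j^+$, and their remaining intersection numbers with components of $\Delta$ vanish.
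\end{enumerate}
\end{proposition}

\begin{proof}
The intersection numbers of the main components with those of $\Delta$ are nonnegative and add up to those of $F_j$. By Lemma \ref{lem:meets}, each nonconstant main component has positive intersection number with $D_j^-\cup D_j^+$. So there are at most two such components, and each is simple.

If the dual tree is a single vertex, we are in case (1) by Theorem \ref{thm:four}. Otherwise consider a leaf of the tree. It is not a constant component, by stability. It does not lie in a lower level, since it would then be a plane and no orbit is contractible. So the leaves are nonconstant main components, and the tree is a path joining two of them. Its interior vertices have valence two, so they are cylinders in lower levels.

If there is no interior vertex, we have two distinct simple spheres joined at a node. Their classes satisfy $A_i\cdot(A_1+A_2)=A_i\cdot F_j=0$ and $A_1\cdot A_2>0$. Hence $A_i^2<0$, which is case (2).

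Otherwise the path descends from the main level and returns to it. No cylinder has two negative punctures, so exactly one has two positive punctures. Any others form two descending chains, each of cylinders with one positive and one negative puncture, between the planes and this cylinder. We regard these chains as part of the junction in case (3); they will play no role.
\end{proof}

Let $\cW$ be the set of planes that occur in case (3) for some $j$, and let $Z\subset X$ be their union. Then
\begin{equation}\label{eq:closure}
\overline{U}_j\subset U_j\cup E\cup Z .
\end{equation}

\begin{lemma}\label{lem:dichotomy}
Let $Q\subset\Int X$ be a connected open set disjoint from $Z$. If $Q$ meets $U_j$, then $Q\setminus E\subset U_j$. Furthermore, case (3) occurs for every $j$.
\end{lemma}

\begin{proof}
The set $U_j\cap(Q\setminus E)$ is nonempty and open, and by \eqref{eq:closure} it is closed in the connected set $Q\setminus E$. If case (3) did not occur for $j$, the same argument would give $\Int X\setminus E\subset U_j$. This is impossible, because $U_j$ misses the collar of $\partial X$.
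\end{proof}

\begin{lemma}\label{lem:plane-limits}
Every sequence in $\cW$ has a subsequence converging to a building that consists of one simple plane in $X$ and a possibly empty chain of cylinders, each with a negative puncture. All its orbits have action at most $4$.
\end{lemma}

\begin{proof}
The planes have area at most $4$. This gives compactness and the bound on the actions. As in the previous proposition, Lemma \ref{lem:meets} shows that the limit has exactly one nonconstant main component, which is simple. If we count the unmatched negative puncture as a leaf, the tree has only two leaves, and so it is a path. Every cylinder on the path has a positive puncture. Following the path from the unmatched puncture, we see that each also has a negative one.
\end{proof}

\subsection{Counting arcs}

For each $j$ choose a limit of type (3). Let $I_j$ be the long arc that Theorem \ref{thm:cylinders} assigns to its cylinder with two positive punctures. Theorem \ref{thm:compactness} gives the following property.
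\begin{equation}\label{eq:deep}
\begin{minipage}{0.8\textwidth}
For every nonempty open interval $I\subset I_j$ and every $s_0<0$, the set $U_j$ meets $(-\infty,s_0)\times\pr^{-1}(I)$.
\end{minipage}
\end{equation}

\begin{proposition}\label{prop:arcs}
The arcs $I_1,\dots,I_N$ are pairwise disjoint.
\end{proposition}

\begin{proof}
Suppose that $I_i$ meets $I_j$, with $i\ne j$. Only finitely many fibers carry orbits of action at most $4$. Choose an open interval $I$ whose closure lies in $I_i\cap I_j$ and avoids these fibers.

We claim that $Q=(-\infty,s_0)\times\pr^{-1}(I)$ is disjoint from $Z$ for $s_0\ll0$. If not, there are planes $w_n\in\cW$ with points over $I$ at which $s\to-\infty$. Some lower-level cylinder or asymptotic orbit of the limit building of Lemma \ref{lem:plane-limits} then meets $\pr^{-1}(\overline I)$. By Theorem \ref{thm:cylinders}(1), this produces an orbit of action at most $4$ over $\overline I$, contrary to the choice of $I$.

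By \eqref{eq:deep}, $Q$ meets both $U_i$ and $U_j$. Lemma \ref{lem:dichotomy} now gives $Q\setminus E\subset U_i\cap U_j=\emptyset$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibered}]
Use the forms $\alpha_n$ of section \ref{sec:fibered}. A component of $S$ of Reeb angle $\Theta$ contains at most $\Theta/\pi+2$ disjoint long arcs. For $\alpha_n$ the sum of these numbers is $b+2n$, with $b$ independent of $n$. Suppose that $(M,\zeta_n)\prec Y_+$ and that $Y_+$ contains a layer of angle $2k\pi$, $k\ge1$. Then $N=2k-1$, and Proposition \ref{prop:arcs} gives $2k-1\le b+2n$. So any integer $C\ge(b+1)/2$ will do. In particular $(M,\zeta_n)\not\prec(M,\zeta_{n+C+1})$.
\end{proof}

\section{Walls and the sharp bound}\label{sec:walls}

In this section $Y=Y_g$, with the form of section \ref{sec:bundles} and the almost complex structure \eqref{eq:J}. We show that $Z$ is a smooth hypersurface, and we use it to find a further interval, of Reeb angle greater than $\pi$, that is disjoint from the arcs $I_j$.

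\subsection{The planes}

\begin{lemma}\label{lem:disjoint}
The planes in $\cW$ are embedded, pairwise disjoint, and disjoint from every $U_j$. The space $\cW$ is compact.
\end{lemma}

\begin{proof}
They are embedded by Theorem \ref{thm:four}. Suppose that distinct planes $w,w'\in\cW$ meet, and let $u_n$ and $u'_n$ be spheres converging to buildings that contain them. The intersection persists, so $u_n$ meets $u'_k$ for all large $n$ and $k$. Then $u_n=u'_k$, so the sequence $u_n$ is eventually constant and does not break. This is a contradiction. The same argument applies if $w'$ is a sphere in $\cM_j$.

Let $w_n\in\cW$. We may assume that they all lie in the same $\overline U_j$ and converge as in Lemma \ref{lem:plane-limits}. Since $P=\emptyset$, Theorem \ref{thm:cylinders}(1) and stability show that the limit is a single plane $w$. It lies in $\overline U_j\setminus U_j\subset E\cup Z$ and meets $E$ in a countable set. So it meets some $w'\in\cW$. If $w\ne w'$, then $w_n$ meets $w'$ for large $n$. This forces $w_n=w'$, which is incompatible with $w_n\to w$. Thus $w\in\cW$.
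\end{proof}

\begin{lemma}\label{lem:normal}
Near $w\in\cW$ the moduli space of planes is a $1$--manifold. A nonzero tangent vector is a nowhere vanishing normal field, and it converges at the puncture to a nonzero multiple of $J\partial_t$.
\end{lemma}

\begin{proof}
The frame $(\partial_t,J\partial_t)$ trivializes the contact structure over all of $Y$. In this frame the linearized Reeb flow for time $T$ is the shear $(y_1,y_2)\mapsto(y_1,y_2+Ty_1)$. So the asymptotic operator of an orbit of action $T$ is
\[
-i\frac{d}{dx}-\begin{pmatrix}T&0\\0&0\end{pmatrix}.
\]
The constant fields $\partial_t$ and $J\partial_t$ have eigenvalues $-T$ and $0$. They account for winding number zero, so every positive eigenvalue has positive winding number. An unconstrained negative puncture therefore has Conley--Zehnder index $0$. The Fredholm index of a plane is $2c_1-1$, where $c_1$ is its Chern number relative to our frame.

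A plane in $\cW$ runs from $\Delta$ to the negative end, so it passes through the region where $J$ is generic. Hence $c_1\ge1$. In a building of type (3) the lower levels have Chern number zero, and $c_1(F_j)=2$. So both planes have $c_1=1$ and index one.

The normal bundle of $w$ has relative Chern number $c_1(w)-1=0$. For a nonzero tangent vector $\eta$, with eigenfunction $v$ as in Theorem \ref{thm:planes}, the number of zeros is therefore minus the winding number of $v$. Both numbers are nonnegative, so both vanish. It follows that $\mu=0$ and that $v$ is a multiple of $J\partial_t$.
\end{proof}

\subsection{The walls}

\begin{proposition}\label{prop:walls}
The space $\cW$ is a finite union of circles, and $Z$ is a properly embedded hypersurface, fibered over $\cW$ by the planes. At each point of $Z$, one of the two local sides is contained in some $U_j\cup E$.
\end{proposition}

\begin{proof}
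Let $w\in\cW$ and $y=w(z_0)$, and let $w_\tau$ parametrize the planes near $w=w_0$. By Lemma \ref{lem:normal}, the map $(\tau,z)\mapsto w_\tau(z)$ embeds a neighborhood of $(0,z_0)$ as a hypersurface $H_y$. This hypersurface divides a small ball $O$ about $y$ into two halves.

If $w_n(z_n)\to y$ with $w_n\in\cW$, then Lemma \ref{lem:disjoint} gives $w_n\to w$ and $z_n\to z_0$. So after shrinking $O$ we have $Z\cap O\subset H_y$. The point $y$ lies in some $\overline U_j$, so $U_j$ meets one of the open half balls. By Lemma \ref{lem:dichotomy}, that half ball lies in $U_j\cup E$. In particular $H_y\cap O\subset\overline U_j$.

Each $w_\tau$ is properly homotopic to $w$, so it has intersection number zero with the spheres of $\cM_j$, and hence misses $U_j$. By \eqref{eq:closure}, $H_y\cap O\subset E\cup Z$. For small $\tau$ we can therefore find $z$ near $z_0$ with $w_\tau(z)\in Z$. As in the previous paragraph, the plane of $\cW$ through this point is one of the $w_{\tau'}$, with preimage near $z_0$. Since our map is an embedding, $\tau'=\tau$. Thus $\cW$ is open in the moduli space, and it is a compact $1$--manifold. The evaluation map of the family of planes over $\cW$ is a proper injective immersion.
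\end{proof}

We call the components of $Z$ \emph{walls}. Each is an oriented plane bundle over a circle, and so it is two-sided. All the planes in one wall are asymptotic to orbits in a single torus $T_{t_0}$. Let $n$ be a primitive integral vector with $\la n,r(t_0)\ra=0$, so that $\la n,q\ra\in\R/\Z$ labels the simple orbits in that torus.

\begin{lemma}\label{lem:graph}
For $s\ll0$ the wall is a graph $t=t_0+\psi(s,q)$, and its planes are the level sets of a function $\la n,q\ra+\nu(s,q)$. Here $\psi$ and $\nu$ tend to zero in $C^1$ as $s\to-\infty$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:planes}, the end of the family $w_\tau$ is asymptotic in $C^1$ to a map
\[
(\tau,\sigma,x)\mapsto\bigl(T\sigma+s(\tau),\ t_0,\ q(\tau)+Tx\,r(t_0)\bigr).
\]
Lemma \ref{lem:normal} says that $\la n,q'(\tau)\ra\ne0$, so this map is a local diffeomorphism onto $\{t=t_0\}$. For $s_0\ll0$, the projection $(s,q)$ is therefore a finite covering from the part $s\le s_0$ of the wall to $(-\infty,s_0]\times T^2$. Its total space is connected. Since the wall is embedded, the sheets are ordered by $t$, and so there is only one sheet. Finally, the function that assigns to $w_\tau$ the label $\la n,q(\tau)\ra$ of its orbit is asymptotic in $C^1$ to $\la n,q\ra$.
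\end{proof}

\subsection{Sectors}

Far down the negative end, the walls divide $X$ into finitely many \emph{sectors}. In the cover $\R\times\R\times T^2$ a sector has the form
\begin{equation}\label{eq:sector}
t_1+\psi_1(s,q)\le t\le t_2+\psi_2(s,q),\qquad t_1\le t_2\le t_1+1 .
\end{equation}
Its \emph{angle} is $\phi_2-\phi_1\ge0$, where $\phi_i=\phi(t_i)$.

Let $G$ be a component of $X\setminus Z$ that meets $\partial X$. It contains part of the collar, so by Lemma \ref{lem:dichotomy} it misses every $U_j$. By Proposition \ref{prop:walls}, $G$ lies on at most one side of each wall. Thus $\overline G$ is a manifold whose boundary consists of walls and components of $\partial X$. Since $X$ is connected and $Z\neq\emptyset$, at least one wall occurs. So $\overline G$ is compact apart from a nonempty set of sectors, and each of its walls bounds exactly one of these.

\begin{proposition}\label{prop:big-sector}
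Some sector of $\overline G$ has angle greater than $\pi$.
\end{proposition}

\begin{proof}
Suppose that all of them have angle at most $\pi$. We modify each sector \eqref{eq:sector} in turn.

\emph{Step 1: straightening.} If the angle is $\pi$, put $\delta=\epsilon=0$. Otherwise choose $\delta>0$ so small that $\phi_2+\delta<\phi_1+\pi-\delta$ and
\begin{equation}\label{eq:legs}
\begin{aligned}
\la a(t),e(\vartheta)\ra&<0&&\text{for $t$ near $t_1$ and }\vartheta\in[\phi_1+\pi-\delta,\phi_1+\pi],\\
\la a(t),e(\vartheta)\ra&>0&&\text{for $t$ near $t_2$ and }\vartheta\in[\phi_2,\phi_2+\delta].
\end{aligned}
\end{equation}
This is possible because $\la a,r\ra=1$, which also gives \eqref{eq:legs} when $\delta=0$. Then choose $\epsilon>0$ much smaller than $\delta$. In both cases \eqref{eq:sine} gives
\begin{equation}\label{eq:bottom}
\la a'(t),e(\vartheta)\ra>0\quad\text{for }t_1-\epsilon<t<t_2+\epsilon,\quad\vartheta\in[\phi_2+\delta,\phi_1+\pi-\delta].
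\end{equation}

Let $\chi(s)$ be a translate of a fixed cutoff function, equal to $1$ for $s\ge s_1$ and to $0$ for $s\le s_1-1$. Replace $\psi_1$ by $\chi\psi_1-(1-\chi)\epsilon$ and $\psi_2$ by $\chi\psi_2+(1-\chi)\epsilon$. The new region lies in the cover, and we glue it abstractly to the rest of $\overline G$. Foliate its two sides by the level sets of $\la n_i,q\ra+\chi\nu_i$, in the notation of Lemma \ref{lem:graph}. For $s_1\ll0$ and $\epsilon$ small, the new leaves are $C^1$--close to trivial cylinders. Since $e^{-s}\omega$ is translation invariant, they are symplectic. Below $s_1-1$ the sector is now the product $\{t_1-\epsilon\le t\le t_2+\epsilon\}$, and the leaves are tangent to $\partial_s$ and $r(t_i)\cdot\partial_q$.

\emph{Step 2: truncating.} In this product region choose a regular embedded path $(s(x),t(x))$ that runs down the first side, across at constant $s$, and up the second side. Round its corners close to the sides, keeping $s$ and $t$ monotone at each corner. Discard the part of the sector below the path. The two walls now join to form a closed boundary component $\Gamma$. Each truncated wall is an oriented disk bundle over a circle, so $\Gamma$ is a union of two solid tori.

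Choose a smooth nonincreasing function $\vartheta(x)$ as follows. It passes from $\phi_1+\pi$ to $\phi_1+\pi-\delta$ on the descending leg, then to $\phi_2+\delta$ on the horizontal leg, and then to $\phi_2$ on the ascending leg. It is constant at the corners and near the ends. Put $p(x)=e^{s(x)}a(t(x))$. By \eqref{eq:legs} and \eqref{eq:bottom},
\[
\la p',e(\vartheta)\ra=e^s\bigl(s'\la a,e(\vartheta)\ra+t'\la a',e(\vartheta)\ra\bigr)>0 .
\]
On the part of $\Gamma$ over the path we have $\omega=dx\wedge\la p',dq\ra$. Put $\beta=\la e(\vartheta+\pi/2),dq\ra$ there. Then
\[
\beta\wedge\omega=\la p',e(\vartheta)\ra\,dx\wedge dq_1\wedge dq_2,\qquad
\beta\wedge d\beta=-\vartheta'\,dx\wedge dq_1\wedge dq_2 .
\]
The form $dx\wedge dq_1\wedge dq_2$ gives the boundary orientation. Indeed, on the horizontal leg the outward normal is $-\partial_s$, so the boundary is oriented by
\[
-\alpha\wedge d\alpha=\det(a,a')\,dt\wedge dq_1\wedge dq_2 .
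\]
Near the ends of the path, $\ker\beta$ is tangent to the foliations of the walls. We obtain a smooth positive confoliation on $\Gamma$ on which $\omega$ is positive.

If the angle is less than $\pi$, then $\vartheta'<0$ somewhere. By Theorem \ref{thm:boundary}(2), $\Gamma$ is weakly convex. If the angle equals $\pi$, then $\vartheta$ is constant, and each disk in one wall is joined by an annulus to a disk in the other. So $\Gamma$ is fibered over the circle by symplectic spheres.

\emph{Step 3: conclusion.} Close up the components of the second kind by Theorem \ref{thm:boundary}(1). We obtain a compact connected symplectic manifold $V$ with weakly convex boundary, and $\partial V$ includes a component of $\partial X$. If some sector had angle $\pi$, then $V$ contains a symplectic sphere of square zero. If some sector had angle less than $\pi$, then $\partial V$ is disconnected and one of its components is a union of two solid tori. Both possibilities contradict Theorem \ref{thm:fillings}.
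\end{proof}

\subsection{Proof of the main theorem}

Let $m(g)$ be the largest integer $m$ such that $g(\theta)>\theta+m\pi$ for some $\theta$. It is finite because $g(\theta)-\theta$ is periodic. The inequality is open in $\theta$, so we may take $e(\theta)$ to have rational slope. After an integral change of the coordinates $q$, we see that $Y_g$ contains a layer of angle $m(g)\pi$ that is a union of fibers.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(t_1,t_2)$ be the interval of the sector found in Proposition \ref{prop:big-sector}. Over any compact subinterval, all points with $s\ll0$ belong to $G$, and $G$ misses every $U_j$. By \eqref{eq:deep}, the image of $(t_1,t_2)$ in $S$ is disjoint from the arcs $I_j$. These arcs therefore lift to intervals of Reeb angle $\pi$ in $[t_2,t_1+1]$, which are disjoint by Proposition \ref{prop:arcs}. Hence
\[
\phi(t_1+1)-\phi(t_1)>\pi+N\pi .
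\]
By \eqref{eq:monodromy} this gives
\begin{equation}\label{eq:final}
m(g)\ge N+1,
\end{equation}
which is the second assertion of the theorem. Applying it to a single layer of angle $2n\pi$ gives the first.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:torus}]
For $k\ge l$ the cobordism is provided by Theorem \ref{thm:surgery}. Suppose that $k<l$. Then $Y_{g+2\pi l}$ contains a layer of angle $m\pi$, with $m=m(g)+2l\ge2$. If $Y_{g+2\pi k}\prec Y_{g+2\pi l}$, then \eqref{eq:final} gives $m(g)+2k\ge m(g)+2l$, which is false. The statement about $T^3$ is the case $g(\theta)=\theta+2\pi$.
\end{proof}

\end{document}
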